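\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,mathtools}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\A{\mathbb{A}}
\newcommand\D{\mathcal{D}}
\newcommand\fo{\mathfrak{o}}
\newcommand\bz{\mathbf{z}}
\newcommand\bs{\mathbf{s}}
\newcommand\bA{\mathbf{A}}
\DeclareMathOperator\disc{disc}
\DeclareMathOperator\vol{vol}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\Sel{Sel}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem*{notation}{Notation}

\begin{document}

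\title{Moments of $6$-torsion and pairs of binary cubic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $h_n(D)$ be the size of the $n$-torsion of the class group of $\Q(\sqrt D)$. We prove an asymptotic formula for the average of $h_2(D)^sh_3(D)$ for every real $s$, and we find the order of magnitude of the mean square of $h_6(D)$. We also prove the Cohen--Lenstra prediction for the mean square of $h_3(D)$, with a power saving.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
For a fundamental discriminant $D$ let $h_n(D)$ count the $n$-torsion elements in the class group of $\Q(\sqrt D)$, and let $\D^\pm(X)$ consist of those $D$ with $0<\pm D\leq X$. Genus theory describes $h_2$, and Davenport and Heilbronn~\cite{DH} showed in $1971$ that $h_3$ has average $c^-=2$ over $\D^-(X)$ and $c^+=4/3$ over $\D^+(X)$. In $2024$ Chan, Koymans, Pagano and Sofos~\cite[Theorems~1.1 and~1.3]{CKPS} proved that the sum of $h_6=h_2h_3$ has order $X\log X$, and more generally that
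\begin{equation}\label{eq:ckps}
\sum_{D\in\D^\pm(X)}h_2(D)^sh_3(D)\asymp X(\log X)^{2^s-1}\qquad(s>0).
\end{equation}
Koymans, Pagano and Sofos~\cite{KPS} then found the order of magnitude for $h_{3\cdot2^k}$. In $2025$ Koymans, Lemke Oliver, Sofos and Thorne~\cite{KLST} obtained an asymptotic formula in the case $s=1$ of~\eqref{eq:ckps}. They use Dirichlet's hyperbola method, which is tied to that value of $s$.

We strengthen~\eqref{eq:ckps} in two ways. The first is an asymptotic formula for all $s$.

\begin{theorem}\label{t:asym}
Fix $s\in\R$ and put $\kappa=2^s$. As $X\to\infty$ we have
\[
\sum_{D\in\D^\pm(X)}h_2(D)^sh_3(D)\sim\frac{C^\pm}{\pi^2\Gamma(\kappa)}\prod_p\frac{p+\kappa}{p+1}\Big(1-\frac1p\Big)^{\kappa-1}\cdot X(\log X)^{\kappa-1},
\]
where $C^-=6/\kappa$ and $C^+=4/\kappa^2$.
\end{theorem}

The second doubles the power of $h_3$.

\begin{theorem}\label{t:order}
Fix $s\in\R$ and $0\leq t\leq2$. For all $X\geq5$ we have
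\[
\sum_{D\in\D^\pm(X)}h_2(D)^sh_3(D)^t\asymp X(\log X)^{2^s-1}.
\]
In particular, $\sum_{D\in\D^\pm(X)}h_6(D)^2\asymp X(\log X)^3$.
\end{theorem}

\begin{remark}[Idea of the proof]
Both theorems are deduced from a count of pairs $(f_1,f_2)$ of binary cubic forms whose discriminants have a given ratio. Fix the leading coefficient $w$ of $f_1$. If $A,B$ are traceless $3\times3$ matrices with $\tr((xA+yB)^2)=0$ identically, then $\det(xA+yB)$ and the characteristic polynomial of $AB-BA$ have proportional discriminants. Our pairs thereby become orbits of a projective unitary group on isotropic planes in an $8$-dimensional quadratic space. Their number is an integral over closed orbits of $\mathrm{PU}(2,1)$ in an arithmetic quotient of $\mathrm{Spin}(4,4)$. These orbits equidistribute as $w$ grows, by the theorem of Einsiedler--Margulis--Venkatesh~\cite{EMV}. The integrand is unbounded, and much of our work goes into controlling the cusp.

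Such pairs $(A,B)$ are representations of the Clifford algebra of a binary cubic form. The relation between the discriminants is a version of the description of its centre by Heerema~\cite{Hee} and Haile~\cite{Hai}.
\end{remark}

\subsection{Applications to $3$-torsion}
The next result is the Cohen--Lenstra prediction for the second moment.

\begin{theorem}\label{t:second}
There is $\delta>0$ such that
\[
\sum_{D\in\D^-(X)}h_3(D)^2=\frac{18}{\pi^2}X+O(X^{1-\delta})
\quad\text{and}\quad
\sum_{D\in\D^+(X)}h_3(D)^2=\frac{22}{3\pi^2}X+O(X^{1-\delta}).
\]
\end{theorem}

\begin{corollary}\label{c:div}
The class number is divisible by $3$ for a set of imaginary quadratic fields of lower density at least $7/16$, and for a set of real quadratic fields of lower density at least $23/144$.
\end{corollary}

These bounds are $0.4375$ and $0.15972\ldots$, while the conjectured densities are $0.43987\ldots$ and $0.15981\ldots$.

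\begin{remark}[Previous results]
Heath-Brown and Pierce~\cite{HBP} bounded the sums in Theorem~\ref{t:second} by $O(X^{23/18+\epsilon})$. According to~\cite[Remark~7.1]{Tame}, Pagano has announced the bound $O(X)$ for imaginary fields, which would give Corollary~\ref{c:div} for those fields with some positive density. We do not use this announcement.
\end{remark}

Theorem~\ref{t:asym} is a case of the following independence statement. We prove it by combining the Daboussi--K\'atai argument~\cite{Kat,BSZ} with the sieve bound of Chan--Koymans--Pagano--Sofos~\cite{CKPS2}.

\begin{theorem}\label{t:mult}
Fix $\kappa>0$ and a multiplicative function $F$ with $|F(n)|\leq\kappa^{\omega(n)}$. Then
\[
\sum_{D\in\D^\pm(X)}F(|D|)\big(h_3(D)-c^\pm\big)=o\big(X(\log X)^{\kappa-1}\big).
\]
\end{theorem}

\subsection{Pairs of cubic forms}
Put $r(D)=h_3(D)-1$ for $D<0$ and $r(D)=3h_3(D)-1$ for $D>0$. The respective averages are $\beta_-=1$ and $\beta_+=3$. Everything above rests on the next theorem.

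\begin{theorem}\label{t:pairs}
There is an absolute constant $\delta>0$ with the following property. Either let $m_1=m_2=1$ and $P(D)=r(D)(r(D)-2)$, or let $m_1,m_2$ be distinct primes congruent to $1$ modulo $8$ and $P(D)=r(m_1D)r(m_2D)$. Then for all square-free $d\leq X^\delta$ coprime to $6m_1m_2$ we have
\[
\sum_{\substack{D\in\D^\pm(X),\ d\mid D\\ \gcd(D,m_1m_2)=1}}\big(P(D)-\beta_\pm^2\big)\ll X^{1-\delta},
\]
where the implied constant depends at most on $m_1$ and $m_2$.
\end{theorem}

\begin{remark}[Limitations]
We do not obtain an asymptotic formula for the sum of $h_6(D)^2$. Theorem~\ref{t:asym} comes without a rate of convergence, so for $s=1$ the results of~\cite{KLST} are more precise.
\end{remark}

\begin{notation}
The letters $p,\ell$ denote primes, $\omega(n)$ is the number of prime divisors of $n$, $\sigma(n)$ is the sum of its divisors, and $n^\sharp$ is the square-full part of $|n|$. We put $N=X^{1/4}$, and $A\lessapprox B$ means that $A\ll_\epsilon X^\epsilon B$ for every $\epsilon>0$. The letter $\delta$ denotes a positive absolute constant that may change from line to line. Exponents written $O(1)$ are absolute.
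\end{notation}

\subsection*{Structure of the paper}
In \S\ref{s:pre} we collect known results. In \S\ref{s:first} we prove by elementary means that the sums in Theorem~\ref{t:second} are $O(X^{1+\epsilon})$, together with tail estimates. The parametrisation by isotropic planes is set up in \S\ref{s:planes} and is used in \S\ref{s:count} to prove Theorem~\ref{t:pairs}. The remaining results are deduced in \S\ref{s:stat}.

\section{Prerequisite lemmas}\label{s:pre}

\subsection{Binary cubic forms}\label{ss:forms}
A \emph{form} is $f=c_0x^3+3c_1x^2y+3c_2xy^2+c_3y^3$. It is integral if the $c_i$ are, and its content is then their greatest common divisor. A \emph{class} is an $\SL_2(\Z)$-orbit of integral forms. We put
\[
\disc f=c_0^2c_3^2-6c_0c_1c_2c_3+4c_0c_2^3+4c_1^3c_3-3c_1^2c_2^2,
\]
which is $-1/27$ times the usual discriminant. The quantities
\begin{equation}\label{eq:wab}
w=c_0,\qquad a=c_1^2-c_0c_2,\qquad b=2c_1^3-3c_0c_1c_2+c_0^2c_3
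\end{equation}
satisfy $b^2-4a^3=w^2\disc f$. For $w\neq0$ they are coordinates for the orbit $[f]$ of $f$ under the translations $x\mapsto x+\tau y$.

For real $n\neq0$ the algebra $\R[\sqrt n]=\R[t]/(t^2-n)$ is $\mathbb C$ or $\R^2$. We give it the maximum norm and put $\partial(\xi)=(\xi-\bar\xi)/\sqrt n$. A real form of discriminant $n$ can be written as $\partial((x\xi+y\xi')^3)$ with $\partial(\bar\xi\xi')=1$, uniquely up to a cube root of unity, and then $a=\xi\bar\xi$ and $\xi^3=(b+w\sqrt n)/2$. The lattice $I_f=\Z\xi+\Z\xi'$ has covolume $\asymp|n|^{1/2}$. We write $\rho(f)|n|^{1/4}$ for the length of its shortest non-zero vector.

\begin{lemma}[Eisenstein; see {\cite[Theorem~13]{Bha}} and~\cite{BV}]\label{l:eis}
Let $D\neq-3$ be fundamental. Let $\Sel(D)$ be the group of $\eta\in\Q(\sqrt D)^\times$, modulo cubes, such that $(\eta)=\mathfrak a^3$ for an ideal $\mathfrak a$. The relation $I_f=\eta^{-1/3}\mathfrak a$ is a bijection between $\Sel(D)$ and the classes of discriminant $D$, and these have trivial stabilisers.
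\end{lemma}

The group $\Sel(D)$ has order $r(D)+1$, and $I_f^3=I_f\bar I_f=\mathcal O_D$ is the maximal order. The identity has $I_f=\mathcal O_D$ and is the only reducible class. Inverse classes are $\mathrm{GL}_2(\Z)$-equivalent, and by Kummer theory two non-trivial classes define isomorphic cubic fields only if they are equal or inverse. Hence, in both cases of Theorem~\ref{t:pairs}, \emph{$P(D)$ counts pairs of irreducible classes of discriminants $m_1D$ and $m_2D$ that define non-isomorphic cubic fields.}

The correspondence also holds over $\Z_\ell$, and we need two consequences for $D$ fundamental at $\ell$. First, an ideal is determined by its cube, so an element of $\SL_2(\Q_\ell)$ relating two integral forms of discriminant $D$ lies in $\SL_2(\Z_\ell)$. Second, if $U$ is the group of units of norm one, then the orbits are indexed by $U/U^3$, their stabilisers are $U[3]$, and $|U/U^3|/|U[3]|=|3|_\ell^{-1}$.

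Use the measure $df/d\disc$, which pulls back to a fixed rational Haar form on $\SL_2$. Let $\beta_\ell$ be the volume of the $\ell$-adic integral forms of discriminant $D$, and $\beta_\infty$ that of the real forms of discriminant $D$ modulo $\SL_2(\Z)$. Then $\beta_\ell$ is independent of $D$, and $\beta_\infty$ depends only on its sign. The real stabiliser has order $3$ for $D<0$ and $1$ for $D>0$, and $\SL_2$ has Tamagawa number $1$. Thus
\begin{equation}\label{eq:mass}
\beta_\infty\prod_\ell\beta_\ell=\beta_\pm.
\end{equation}

\begin{lemma}[See~\cite{BTT}]\label{l:first}
For square-free $d\leq X^\delta$ and $j\in\{0,1\}$ we have
\[
\sum_{D\in\D^\pm(X),\ d\mid D}r(D)^j=\frac{3\beta_\pm^jX}{\pi^2\sigma(d)}+O(X^{1-\delta}).
\]
\end{lemma}

For $k\geq1$ let $k_j$ be the largest integer whose $j$-th power divides $k$, and put $r(1)=0$. The next bound follows from work of Datskovsky--Wright~\cite{DW} and Scholz's reflection theorem. The deduction for cubic rings is written out in~\cite[\S2]{KLST}.

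\begin{lemma}\label{l:dw}
If $D_0$ is fundamental or $1$, then there are $O_\epsilon(k^\epsilon k_3(r(D_0)+1))$ classes of discriminant $D_0k^2$.
\end{lemma}

\subsection{A sieve bound}
\begin{lemma}\label{l:sieve}
Fix $\kappa>0$ and $\delta\in(0,1)$. Let $\mathcal P$ be a finite set of primes exceeding $3$, let $\nu(D)$ count those dividing $D$, and put $\Pi=\prod_{p\in\mathcal P}\frac{p+\kappa}{p+1}$. Suppose that $\gamma>0$ and that $\chi_X:\D^\pm(X)\to[0,\infty)$ satisfies
\[
\sum_{d\mid D}\chi_X(D)=\frac{\gamma X}{\sigma(d)}+O(X^{1-\delta})
\]
for all square-free $d\leq X^\delta$ coprime to $6$ and to $\mathcal P$. Then for all sufficiently large $X$,
\[
\sum_D\chi_X(D)\kappa^{\omega(D)-\nu(D)}\ll\frac\gamma\Pi X(\log X)^{\kappa-1},
\]
where the implied constant depends only on $\kappa$ and $\delta$.
\end{lemma}

\begin{proof}
This is a special case of the main theorem of~\cite{CKPS2}, restated as~\cite[Theorem~2.3]{CKPS}. In the notation there, let $c_D$ be the largest divisor of $D$ coprime to $6$ and $\mathcal P$. Take $M=\gamma X$, $\theta=\xi=\delta/2$ and $\alpha=2$, and let $h=1/\sigma$ on square-free integers coprime to $6$ and $\mathcal P$, with $h=0$ elsewhere. For large $X$ the other constants in the hypotheses are absolute. The resulting bound is $O(M\prod_{p\leq M}(1-h(p))(1+\kappa h(p)))$.
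\end{proof}

\subsection{Closed orbits}
\begin{lemma}[Einsiedler--Margulis--Venkatesh, {\cite[Theorem~1.3]{EMV}}]\label{l:emv}
Let $G$ be a semisimple $\Q$-group and $\Gamma\subset G(\Q)$ a congruence subgroup. Let $H\subset G(\R)$ be connected and semisimple, without compact factors, and suppose that its Lie algebra has trivial centraliser. There are $\delta,j>0$ depending only on $G(\R)$ and $H$, and $M_1$ depending also on $\Gamma$, with the following property. For every closed orbit $xH\subset\Gamma\backslash G(\R)$ and every $M\geq M_1$ there is a group $H'\supset H$ such that $xH'$ is closed of volume at most $M$, and the averages of any $F\in C_c^\infty$ over $xH$ and $xH'$ differ by at most $M^{-\delta}\mathcal S_j(F)$.
\end{lemma}

Here $\mathcal S_j$ is an $L^2$-Sobolev norm of degree $j$, with a polynomial weight in the cusp.

\section{A first bound for the mean square}\label{s:first}

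\begin{definition}[Exceptional classes]
Fix a large absolute constant $C_0$ and let $1\leq T\leq X^{1/40}$. A non-trivial class $f\in\Sel(D)$ is \emph{exceptional} if $\rho(f)<1/T$, or if some primitive $\xi\in I_f$ with $|\xi|\leq T^3|D|^{1/4}$ has $\partial(\xi^3)^\sharp>T^{C_0}$. Let $r_T(D)$ be the number of exceptional classes.
\end{definition}

\begin{proposition}\label{p:first}
Summing over fundamental discriminants, we have
\[
\sum_{|D|\leq X}(r(D)+1)^2\lessapprox X\qquad\text{and}\qquad\sum_{|D|\asymp X}r_T(D)^2\lessapprox XT^{-2}.
\]
\end{proposition}

Like Heath-Brown~\cite{HB}, we turn cubic congruences into lattice conditions. Our gain comes from using all four cyclic subgroups of $(\Z/3\Z)^2$. Given two independent classes in $\Sel(D)$, with lattices $I_1$ and $I_2$, put $I_3=\bar I_1\bar I_2$ and $I_4=\bar I_1I_2$.

\begin{lemma}\label{l:four}
Fix an integer $w_1\neq0$ and positive $\rho_1,\dots,\rho_4\leq X$, and put $R=\rho_1\rho_2/\rho_3$. Consider the choices of $|D|\asymp X$, two independent classes, and a primitive $\xi_1\in I_1$, such that $\partial(\xi_1^3)=w_1$, $|\xi_1|\asymp\rho_1N$, and the shortest vector of $I_i$ has length $\asymp\rho_iN$ for $i=2,3,4$. Their number is
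\[
\lessapprox\frac{R^4N^3}{\rho_1^3}\Big(1+\frac1{R^2}+\frac1{\rho_4R}\Big).
\]
\end{lemma}

\begin{proof}
Let $\xi_2$ be a shortest vector of $I_2$. For $\xi_3\in I_3$, $\xi_4\in I_4$ and cyclic permutations $(i,j,k)$ of $(1,2,3)$ define the integers
\begin{gather*}
w_i=\partial(\xi_i^3),\qquad a_i=\xi_i\bar\xi_i,\qquad s_i=\partial(\xi_i^2\bar\xi_j\bar\xi_k),\qquad z_i=\partial(\xi_j\bar\xi_k\xi_4),\\
z=\partial(\xi_1\xi_2\xi_3),\qquad u=\partial(\xi_1^3\bar\xi_2^3),\qquad n=z^3-w_1w_2w_3.
\end{gather*}
Independence gives $w_1w_2u\neq0$. Expanding both sides verifies that
\begin{gather}
na_i=zs_i^2-w_is_js_k,\qquad nu=w_2s_1^3-w_1s_2^3,\label{eq:id1}\\
\bar\xi_3u=\xi_1\bar\xi_2^2s_1-\bar\xi_1^2\xi_2s_2,\qquad z_1s_1+z_2s_2+z_3s_3=0.\label{eq:id2}
\end{gather}

\emph{Common factors.} Let $g$ be the product of the primes dividing $\gcd(D,a_1,a_2)$. Suppose that $\ell\mid a_i$ with $i\in\{1,2\}$. As $\xi_i$ is primitive, $\ell$ is not inert. If $\ell$ splits then $\ell\nmid w_i$. If $\ell$ ramifies then $\xi_i$ is locally a uniformiser times a generator of $I_i$, and $\ell\,\|\,w_i$. It follows that $g$ divides $w_1,w_2,z$ and $\bs=(s_1,s_2,s_3)$.

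Let $g_0$ and $G$ be the contents of $z$ and $n$ as polynomials in $\xi_3$. Then $\xi_1\xi_2\in g_0I_1I_2$, and multiplying by $\bar\xi_1$ or $\bar\xi_2$ shows that $g_0\mid\gcd(a_1,a_2)$. Take coordinates on $I_3$ in which $z=g_0x$. The coefficients of the form $w_3$ satisfy $\gcd(c_1,c_2,c_3)^2\mid D$, so this gcd is at most $2$. Hence $G\mid6\gcd(w_1w_2,g_0^3)$, and therefore $G\mid6g^2$.

\emph{Choice of $\xi_3$.} For unit vectors $\xi_1,\xi_2$ in $\mathbb C$ or $\R^2$, neither $n$ nor $\bs$ vanishes identically in $\xi_3$. Indeed, if $\xi_1\xi_2\neq0$ then $s_3\neq0$, and $z^3$ is a non-zero cube while $w_3$ is not a cube. If $\xi_1\xi_2=0$ then $z=0$, $w_1w_2\neq0$ and $s_1\neq0$.

Put $(R_1,R_2,R_3)=(\rho_1,\rho_2,1/\rho_3)$. By compactness, the ball $|\xi_3|\leq X^\epsilon R_3N$ contains a ball of comparable radius on which $|n|\gg(RN)^3$ and $\max_i|s_i|/R_i\gg RN^2$. In the coordinates of a reduced basis of $I_3$, this ball contains a square of side $\gg X^\epsilon$. There we can find a point, with $z\neq0$ and non-zero second coordinate, at which the primitive quintic form $na_3/G$ has bounded valuation at $2$ and $3$ and is coprime to all other primes dividing $w_1w_2u$. This follows from the sieve of Eratosthenes: a prime $\ell\geq5$ excludes at most five lines modulo $\ell$, and the total error is $X^{o(1)}$ times the side.

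Divide this point by the gcd of its coordinates, which is $O(X^\epsilon)$. We obtain a primitive $\xi_3$ with
\[
(RN)^3\lessapprox|n|,\qquad RN^2\lessapprox\max_i|s_i|/R_i\lessapprox RN^2.
\]
By~\eqref{eq:id2} we have $\gcd(s_1,s_2)\mid u$, and by~\eqref{eq:id1} we have $\gcd(\bs)^2\mid na_3$. Thus $\gcd(\bs)\ll g$. The largest divisor $n'$ of $n$ coprime to $6w_1w_2$ is coprime to $u$ and satisfies $n'\gg|n|/g^2$.

\emph{Counting.} The data $(w_1,w_2,w_3,z,\bs)$ determine the object being counted. Indeed, \eqref{eq:id1} gives $a_1,a_2$ and $u$. The traces $b_i=\xi_i^3+\bar\xi_i^3$ are then found from
\[
w_1b_2-w_2b_1=2u\neq0,\qquad w_1^2b_2^2-w_2^2b_1^2=4(w_1^2a_2^3-w_2^2a_1^3),
\]
and they give $D$, $\xi_1^3$ and $\xi_2^3$.

For each $g\mid w_1$ there are $\lessapprox R^4N^3\rho_1^{-3}g^{-2}$ choices of $(w_2,w_3,z)$, because $w_2$ and $z$ are non-zero multiples of $g$. Fix one. By~\eqref{eq:id1}, both $s_1$ and $s_2$ are units modulo $n'$, and $\bs$ lies on one of at most $3^{\omega(n')}$ lines modulo $n'$. Fix the line and one solution $\bs$ on it, along with its lattice $I_4$.

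For any other solution $\bs'$ on this line, the linear form $\xi_4\mapsto\sum_iz_is_i'$ on $I_4$ takes values in $gn'\Z$, by~\eqref{eq:id2}. These values are $\lessapprox(RN)^2|\xi_4|$. A reduced basis of $I_4$ has lengths $\asymp\rho_4N$ and $\asymp N/\rho_4$, so the number of possible linear forms is
\[
\lessapprox g^2\Big(1+\frac{\rho_4}R\Big)\Big(1+\frac1{\rho_4R}\Big).
\]
The map $\xi_4\mapsto(z_1,z_2,z_3)$ is injective. Otherwise the three numbers $\xi_j\bar\xi_k$, whose product is rational, would be rationally proportional, forcing $u=0$. So the linear form determines $\bs'$ modulo $\Q\bs\cap g\Z^3$. As $\gcd(\bs)\ll g$, this leaves $\lessapprox1$ choices for $\bs'$. Summing over $g$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:first}]
Since $\mathrm{PGL}_2(\mathbb F_3)\cong S_4$, a subgroup $(\Z/3\Z)^2$ of $\Sel(D)$ has a basis for which the minima $\rho_iN$ of the $I_i$ satisfy $\rho_1\leq\dots\leq\rho_4\ll1$. Then $R\leq\rho_1$. Apply Lemma~\ref{l:four} in dyadic ranges, with $\xi_1$ a shortest vector, and sum over $0<|w_1|\ll\rho_1^3N$. This gives $\lessapprox XR^2\leq X\rho_1^2$ subgroups. Hence $\sum r(D)(r(D)-2)\lessapprox X$, which is the first bound.

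It also follows that there are $\lessapprox XT^{-2}$ independent pairs for which some $\rho_i\ll1/T$. If one of the remaining independent pairs has an exceptional first class, then it has a vector $\xi_1$ with $1/T\ll|\xi_1|/N\ll T^3$ and $w_1^\sharp>T^{C_0}$. There are $O(T^{9-C_0/2}N)$ such $w_1$, and by Lemma~\ref{l:four} each accounts for $\lessapprox T^{O(1)}N^3$ pairs. This is acceptable for large $C_0$.

The dependent pairs number at most $2\sum r_T(D)$. A primitive $\xi$ with $|\xi|\leq\rho N$ and $\partial(\xi^3)=w\neq0$ gives a form with $c_0=w$ and $0\leq c_1<|w|$. For $\rho\ll T^3$, the bounds $a\ll\rho^2N^2$ and $b^2-4a^3\ll w^2X$ leave $O(\rho^2N^2/|w|)$ choices of $c_2$ and then $O(N^2/|w|)$ choices of $c_3$. So there are $O(\rho^2X/|w|)$ such forms. We conclude by summing over all $w$ with $\rho\asymp1/T$, and over $w^\sharp>T^{C_0}$ with $\rho\asymp T^3$.
\end{proof}

For $n=D_0k^2$ as in Lemma~\ref{l:dw} put $r^*(n)=k_2k_3(r(D_0)+1)$. A form of discriminant $n$ has content $O(k_2)$. The series $\sum_k(k_2k_3)^2k^{-2+1/7}$ converges, as its Euler product shows. Proposition~\ref{p:first} therefore gives, for $Q\geq1$,
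\begin{equation}\label{eq:rstar}
\sum_{0<|n|\leq X,\ k\geq Q}r^*(n)^2\lessapprox XQ^{-1/7}.
\end{equation}

\section{Isotropic planes}\label{s:planes}
In \S\S\ref{s:planes}--\ref{s:count} we fix $m_1,m_2$ as in Theorem~\ref{t:pairs}. Implied constants may depend on them, but exponents do not.

\subsection{The parametrisation}
Put $m=m_2/m_1$, $\theta=\sqrt{-m/3}$ and $E=\Q(\theta)$. Let $S$ be the set of primes dividing $6m_1m_2$. None of them splits in $E$. From now on $w$ is a positive integer with $\ell^2\nmid w$ for all $\ell\in S$.

Let $V=\Q\oplus\mathfrak{sl}_2(\Q)\oplus\Q^2\oplus\Q^2=\Q^8$. We identify $(t,M,\mathbf a,\mathbf b)\in V$ with the matrix
\[
\begin{pmatrix}t+\theta M&\mathbf c\\ \theta\bar{\mathbf c}^TJ/w&-2t\end{pmatrix},
\qquad\mathbf c=\mathbf a+w\theta\mathbf b,\qquad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]
These are the traceless matrices that are self-adjoint for the Hermitian form $\mathrm{diag}(\theta J,w)$. The quadratic form
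\[
q(A)=\tfrac12\tr(A^2)=3t^2-\theta^2\det M+2\theta^2\det(\mathbf a,\mathbf b)
\]
has signature $(4,4)$ and \emph{does not depend on $w$}. Let $G=\mathrm{Spin}(q)$. The projective unitary group $H_w$ of the Hermitian form acts on $V$ by conjugation. Its fundamental group has order $3$, so this action lifts to an embedding $H_w\subset G$. Identifying its Lie algebra with $\theta V$ gives Haar measures on all $H_w(\Q_v)$, and their product is the Tamagawa measure.

Let $L=M_0^{-1}\Z^8$, where $M_0$ is a product of primes in $S$ to be fixed below. Let $K_\ell$ be the stabiliser of $L_\ell=L\otimes\Z_\ell$ in $H_w(\Q_\ell)$.

A \emph{frame} is a basis $\bA=(A,B)$ of a totally isotropic plane in $V$. Let $Y$ be the variety of frames. To a frame we attach the forms
\[
f_1=w\det(x+y\theta[A,B]),\qquad f_2=mw\det(xA+yB),
\]
and we put $\pi(\bA)=([f_1],f_2)$. This map is defined over $\Q$. It is equivariant for $\SL_2$, which fixes $f_1$. Let $Z_w$ be the variety of pairs $\bz=([f_1],f_2)$ such that $f_1$ has leading coefficient $w$ and
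\begin{equation}\label{eq:D}
D:=\disc(f_1)/m_1=\disc(f_2)/m_2
\end{equation}
is non-zero. We call $\bz$ \emph{integral} if $f_2$ is integral and $[f_1]$ contains an integral form.

\begin{lemma}\label{l:param}
Every frame satisfies~\eqref{eq:D}, and $\pi^{-1}(Z_w)\to Z_w$ is an $H_w$-torsor. For $\ell\notin S$ the following hold.
\begin{enumerate}
\item The image of a frame in $L_\ell^2$ is integral.
\item If $\bz\in Z_w(\Q_\ell)$ is integral and $\ell^2\nmid D$, then $\pi^{-1}(\bz)\cap L_\ell^2$ is exactly one $K_\ell$-orbit.
\item We have $\vol K_\ell\asymp|w|_\ell^3$, and $\vol K_\ell=1+O(\ell^{-2})$ if $\ell\nmid w$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a frame in $L_\ell^2$, the upper left $2\times2$ block of $\theta[A,B]$ differs by an integral matrix from the scalar $\tau=-\theta^2\det(\mathbf a_A,\mathbf a_B)/w$. So $\theta[A,B]-\tau$, like $A$ and $B$, is integral except for a denominator $w$ in its last row. This gives (1).

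Let $\fo$ be either an algebraically closed field of characteristic zero or the completed maximal unramified extension of $\Z_\ell$. After a diagonal conjugation, $L\otimes\fo$ consists of the traceless matrices whose entries lie in $\fo$, except that $A_{31},A_{32}\in w^{-1}\fo$, and which satisfy
\[
wA_{31}\equiv A_{23},\qquad wA_{32}\equiv-A_{13}\pmod w.
\]
It is preserved by the image $\mathcal K$ in $\mathrm{PGL}_3$ of the group of $h\in\mathrm{GL}_3(\fo)$ with
\[
h_{13}\equiv h_{23}\equiv0,\qquad h_{11}h_{22}-h_{12}h_{21}\equiv h_{33}^2\pmod w.
\]
We claim that $\mathcal K$ acts simply transitively on the frames in $(L\otimes\fo)^2$ above $\bz$. Here $\bz\in Z_w(\fo)$ is arbitrary in the field case, and is as in (2) otherwise.

\emph{A normal form.} Using $\SL_2(\fo)$, assume that $f_2/m$ is monic with no $x^2y$ term. Then $A^3=1/w$. Let $\mathcal R=\fo[\varpi]/(\varpi^3-w)$, with basis $1,\varpi,\varpi^2$. Let $\varsigma$ be its automorphism $\varpi\mapsto\zeta\varpi$, where $\zeta$ is a primitive cube root of unity. The matrix $A$ is $\mathcal K$-conjugate to multiplication by $\varpi^{-1}$. If $w$ is a unit, this holds because the differences of the eigenvalues are units. Otherwise conjugate by the matrix with columns $A^2e_3,Ae_3,e_3$. It is integral and its determinant is congruent to $w\det A=1$ modulo $w$, so it lies in $\mathcal K$.

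Now $B$ is orthogonal to $1,A,A^2$ for the trace form, so
\[
B=\varpi^{-2}(u\varsigma-\varsigma^{-1}v),\qquad u=\sum_{i=0}^2u_i\varpi^i,\qquad v=\sum_{i=0}^2v_i\varpi^i.
\]
It sends $\varpi^j$ to $\sum_i(\zeta^ju_i-\zeta^{-i-j}v_i)\varpi^{i+j-2}$. Thus $B\in L\otimes\fo$ if and only if
\begin{equation}\label{eq:cong}
u,v\in\mathcal R,\qquad u_0\equiv v_0,\qquad u_1\equiv-v_1\pmod w.
\end{equation}
The condition $q(B)=0$ says that $\gamma=uv$ has the shape $\gamma_0+\gamma_2\varpi^2$. Let $U,U'$ be the norms of $u,v$, so that $UU'=\gamma_0^3+w^2\gamma_2^3$. Computing in an eigenbasis of $\varpi$ gives
\begin{equation}\label{eq:two}
\begin{split}
w\det(xA+B)&=x^3+3\zeta^2\gamma_2x+(U-U')/w,\\
\det\big(x-w[A,B]/(\zeta-\zeta^2)\big)&=x^3-3\gamma_0x+U+U'.
\end{split}
\end{equation}
The second discriminant is $w^2$ times the first. This gives~\eqref{eq:D} on a dense set of frames, hence on all. The point $\bz$ is equivalent to the data $(\gamma_0,\gamma_2,U,U')$. After scaling $y$ by a unit, the invariants~\eqref{eq:wab} of $f_1$ are $a=\gamma_0$ and $b=U+U'$. A unit $t\in\mathcal R^\times$ defines an element of $\mathcal K$ that fixes $A$ and sends $(u,v)$ to $(\varepsilon u,\varepsilon^{-1}v)$, where $\varepsilon=t/\varsigma(t)$.

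\emph{The case where $w$ is a unit.} Here $\mathcal R=\fo^3$. By our hypothesis on $D$, one of $\gamma_0,\gamma_2,U,U'$ is a unit. So either two coordinates of $\gamma$ are units, or one of $U,U'$ is. In each case we can normalise two specified coordinates of $u$ or of $v$ to be $1$, by a unique $t$ modulo scalars. The remaining coordinates then exist and are uniquely determined by $\gamma,U,U'$.

In particular, the geometric fibres of $\pi$ over $Z_w$ are free orbits. As $\pi^{-1}(Z_w)$ is affine and $H_w$ is reductive, $\pi^{-1}(Z_w)$ is a torsor over its quotient. This quotient maps bijectively, hence isomorphically, onto the smooth variety $Z_w$.

\emph{The case $\ell\mid w$.} Let $w,c_1,c_2,c_3$ be the coefficients of an integral form in $[f_1]$. Since $f_2$ is integral, $w\mid U-U'$.

If $c_1$ is a unit, then $U\equiv c_1^3$ and $\gamma_0\equiv c_1^2$ modulo $w$. Let $u\in\fo$ be the cube root of $U$ congruent to $c_1$. Then $u$ and $v=\gamma/u$ satisfy~\eqref{eq:cong}.

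If $\ell\mid c_1$, then $\ell^2\nmid D$ forces $\ell\,\|\,w$ and $\ell\,\|\,D$, and so $\gamma_2$ is a unit. Also $\ell\mid\gamma_0$ and $\ell^2\mid U+U'$. Hence $U/w$ is a unit whose square is $-\gamma_2^3$ modulo $\ell$. It has a cube root $u_1$ with $u_1^2\equiv-\gamma_2$. Then $u=u_1\varpi$ and $v=\gamma/u$ satisfy~\eqref{eq:cong}.

In the first case $U$ is a unit, and in the second $\mathcal R$ is a discrete valuation ring. So any other solution is $(\varepsilon u,\varepsilon^{-1}v)$ with $\varepsilon\in\mathcal R^\times$ of norm one. In the residue field $\varepsilon^3=1$, while~\eqref{eq:cong} gives $\varepsilon^2=1$. Thus $t=1+\varepsilon+\varepsilon\varsigma(\varepsilon)$ is a unit, and $t/\varsigma(t)=\varepsilon$. This proves the claim.

\emph{Descent.} Frames with unit $D$ exist over $\fo$: take $u=1$, with $v=1+\varpi^2$ if $\ell\mid w$ and $v=0$ otherwise. The full stabiliser of $L\otimes\fo$ acts freely on their fibres, so it equals $\mathcal K$. Now $\mathcal K$ is the group of points of a smooth group scheme with connected fibres. Indeed, for $\ell\mid w$ the special fibre is an extension of $\SL_2$ by a connected unipotent group. Lang's theorem therefore gives (2). The Lie algebra of this group scheme has index $|w|_\ell^{-3}$ in $\theta L_\ell$, which gives (3).
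\end{proof}

\subsection{Unfolding}
Write $[G]=G(\Q)\backslash G(\A)$, and similarly $[H_w]$, with the Tamagawa measures. For a product $\Phi=\prod_v\Phi_v\geq0$ on $Y(\A)$ put
\[
\widehat\Phi(g)=\sum_{\bA\in Y(\Q)}\Phi(g^{-1}\bA),\qquad
\pi_*\Phi_v(\pi(\bA))=\int_{H_w(\Q_v)}\Phi_v(h^{-1}\bA)\,dh,
\]
and let $\pi_*\Phi_v$ vanish outside $\pi(Y(\Q_v))$. On $Y$ we use the gauge form obtained by dividing $dA\,dB$ by the differentials of the three defining quadrics. On $Z_w$ we use the quotient of
\[
dD\wedge\frac{df_1}{d\disc}\wedge\frac{df_2}{d\disc}
\]
by $dw\wedge d\tau$, where $\tau$ is the translation parameter.

\begin{lemma}\label{l:unfold}
Both $[G]$ and $[H_w]$ have measure $1$. For $v\in S\cup\{\infty\}$ every point of $Z_w(\Q_v)$ lifts to $Y(\Q_v)$. If $\Phi_\infty$ vanishes where $D=0$, then
\[
\int_{[H_w]}\widehat\Phi=\sum_{\bz\in Z_w(\Q)}\prod_v\pi_*\Phi_v(\bz),\qquad
\int_{[G]}\widehat\Phi=\prod_v\int_{Y(\Q_v)}\Phi_v=\prod_v\int_{Z_w(\Q_v)}\pi_*\Phi_v.
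\]
\end{lemma}

\begin{proof}
Spin groups and special unitary groups have Tamagawa number $1$, see~\cite{Weil}. The character group of the fundamental group of $H_w$ is $\Z/3\Z$ twisted by $E$. It has no invariants, and its Tate--Shafarevich group vanishes because $E/\Q$ is cyclic. By Ono's formula~\cite{Ono}, $H_w$ has Tamagawa number $1$.

At a prime that does not split in $E$ there are no local invariants either. Hence $H^1(\Q_\ell,H_w)$ is trivial, by Kneser's theorem and local duality. The only non-trivial class in $H^1(\R,H_w)$ twists $q$ into a definite form. Such a form has no frames, so this class is not that of a fibre of $\pi$.

By the Hasse principle for adjoint groups~\cite[Chapter~6]{PR}, a rational point that lifts everywhere locally lifts to $Y(\Q)$. The first formula follows by unfolding.

The stabiliser of a frame in $G$ is an extension of an isotropic $\mathrm{Spin}_4$ by a unipotent group, so it has Tamagawa number $1$. By Witt's theorem and the surjectivity of the spinor norm of an isotropic space, $G$ is transitive on the rational and adelic points of $Y$. Unfolding gives the second equality.

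Finally, compare the gauge form of $Y$ with the product of those of $Z_w$ and $H_w$. Their ratio is a nowhere vanishing $\SL_2$-invariant function on $Z_w$. It is thus a unit on $\{(a,b):b^2\neq4a^3\}$, hence a constant times a power of $D$. Under scaling of frames the two forms have degrees $16-6$ and $4+6$, so the ratio is constant. By scaling $f_1$ and $f_2$ it equals $cw^{-3}$, with $c\in\Q^\times$ independent of $w$. The product formula gives the last equality.
\end{proof}

By compactness we can now fix $M_0$, independently of $w$, so that for $\ell\in S$ every integral $\bz\in Z_w(\Q_\ell)$ with $v_\ell(D)\leq3$ lifts to $L_\ell^2$. Also $\vol K_\ell\asymp1$ for $\ell\in S$. Thus $K=\prod_\ell K_\ell$ has volume $w^{-3+o(1)}$.

Let $g_w\in G(\R)$ act by $(\mathbf a,\mathbf b)\mapsto(w^{1/2}\mathbf a,w^{-1/2}\mathbf b)$. The matrix attached to $g_wA$ with parameter $w$ is conjugate, by $\mathrm{diag}(\sqrt w,\sqrt w,1)$, to the one attached to $A$ with parameter $1$. Hence $g_w^{-1}H_w(\R)g_w=H_1(\R)\cong\mathrm{PU}(2,1)$. We let $\|A\|$ be the Euclidean norm of $g_w^{-1}A$, and we measure derivatives after the same change of variables. With this convention, the real picture depends on $w$ only through the factor $w$ in $f_1$ and $f_2$. It depends on $m$ only through a rescaling of coordinates.

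\subsection{Multiplicities}
When $D$ is not square-free an upper bound will suffice.

\begin{lemma}\label{l:mult}
Let $\bA$ be a rational frame with $D\neq0$.
\begin{enumerate}
\item The set of $h\in H_w(\A_{\mathrm f})$ with $h^{-1}\bA\in\prod_\ell L_\ell^2$ is empty unless $\pi(\bA)$ is integral up to a fixed denominator. Its volume is $\ll_\epsilon|wD|^\epsilon w^{-3}w^\sharp\,\mathrm{cont}(f_2)^2$.
\item The set of $h\in H_w(\R)$ for which $h^{-1}\bA$ spans a parallelogram of area at most $R$ has volume $\ll_\epsilon(w^4R^6/|D|)^{1/2+\epsilon}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The integrality is Lemma~\ref{l:param}(1) outside $S$, and is clear at $S$. Fix a prime $\ell$, let $e=v_\ell(w)$, and let $c$ be the valuation of the content of $f_2$. Using $\SL_2(\Z_\ell)$ we may assume that $|\det A|_\ell\asymp\ell^{e-c}$.

Let $\mathsf T$ be the centraliser of $A$, a torus of dimension $2$, with the measure given by the trace form. Its maximal compact subgroup $\mathsf T^0$ has volume $O(1)$. If $3\nmid v_\ell(\det A)$, then $A$ generates a totally ramified cubic extension and the volume is $O(1/\ell)$.

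Let $\mathcal I$ be the volume of the set of $h\in\mathsf T(\Q_\ell)\backslash H_w(\Q_\ell)$ with $h^{-1}A\in L_\ell$. By Weyl's integration formula, the measure $dA/(dq\,d\det)$ on the orbit of $A$ is $\asymp|\det A|_\ell$ times the quotient measure. Multiplying the vectors $h^{-1}A$ by units therefore produces a subset of $L_\ell\cap\{q=0\}$ of $dA/dq$-measure $\gg|\det A|_\ell^2\mathcal I$. This measure is $O(1)$. It is $O(1/\ell)$ if $c\geq1$, since for $\ell\notin S$ the form $w\det$ does not vanish identically on the quadric modulo $\ell$. Hence $\mathcal I\ll\ell^{2c-2e}$, with a further factor $1/\ell$ if $c\geq1$.

The element of $H_w$ carrying one frame to another in the same fibre is a polynomial in the two frames, $w^{\pm1}$ and $D^{-1}$. So for given $h$, the $t\in\mathsf T(\Q_\ell)$ with $(th)^{-1}\bA\in L_\ell^2$ lie in $O((1+|v_\ell(w)|+|v_\ell(D)|)^2)$ cosets of $\mathsf T^0$. Apart from this factor, the local volume divided by $\vol K_\ell$ is $O(\ell^{e+2c})$. When $e=1$ it is $O(\ell^{2c})$, because one of the two savings of $1/\ell$ applies. For $\ell\notin S$ with $\ell\nmid D$ the ratio is at most $1$, by Lemma~\ref{l:param}(2). This proves (1).

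For (2) we may scale so that $w=R=1$. The same argument over $\R$, with $[1/2,1]$ in place of the units, gives
\[
\vol\{h:\|h^{-1}\bA\|\leq2\}\ll_\epsilon|D|^{-\epsilon}\|f_2\|^{-2}.
\]
The set is empty unless $\|f_2\|\ll1$. A frame of area at most $1$ is moved into the ball of radius $2$ by a set of $\gamma\in\SL_2(\R)$ of measure $\gg1$. So it suffices to integrate the last bound over $\gamma$. We may assume that $f_2$ is $|D|^{1/4}$ times one of two fixed forms without repeated roots, and then $\|\gamma f_2\|\gg|D|^{1/4}\|\gamma\|$. The set $\|\gamma\|\leq t$ has measure $O(t^2)$, so the integral is $O(|D|^{-1/2-\epsilon})$.
\end{proof}

\section{Counting pairs of forms}\label{s:count}

\subsection{Proving equidistribution}
For $g\in G(\A)$ let $\Lambda_g$ be the lattice $V\cap g\prod_\ell L_\ell$, with the norm $\|g_\infty^{-1}\,\cdot\,\|$. Let $\lambda_1\leq\dots\leq\lambda_8$ be its successive minima. The values of $q$ on $\Lambda_g$ have bounded denominators, and for $g\in H_w(\A)$ so do those of $w\det$. We have $\lambda_i\lambda_{9-i}\asymp1$. On a Siegel domain, Haar measure has density $\asymp\lambda_1^6\lambda_2^4\lambda_3^2$ with respect to the measures $d\lambda_i/\lambda_i$. Therefore, on $[G]$,
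\begin{equation}\label{eq:haar}
\vol\{\lambda_1\leq\eta\}\ll\eta^5,\qquad\int_{\lambda_1\leq\eta}(\lambda_1\lambda_2\lambda_3\lambda_4)^{-2}\ll\eta^3.
\end{equation}

\begin{lemma}\label{l:equi}
Let $Q\geq2$. Let $F$ be a smooth function on $[G]$, invariant under a principal congruence subgroup of level at most $Q$. Suppose that $F$ vanishes where $\lambda_1<1/Q$ and that its derivatives of order $j\geq0$ are $O_j(Q^{j+1})$. Then
\[
\int_{[H_w]}F=\int_{[G]}F+O(Q^{O(1)}w^{-\delta}).
\]
\end{lemma}

\begin{proof}
First let the level be $1$, so that $F$ is a function on $\Gamma\backslash G(\R)$ by strong approximation. The space $[H_w]/K$ is a finite union of $H_w(\R)$-orbits, of total volume $w^{3+o(1)}$, and each embeds as a closed orbit in $\Gamma\backslash G(\R)$.

By strong approximation for $\mathrm{SU}_3$, these orbits are indexed by the abelian quotient of $H_w(\A_{\mathrm f})$ by $H_w(\Q)$, $K$ and the image of $\mathrm{SU}_3(\A_{\mathrm f})$. So they have equal volume. Conjugation by $\mathrm{diag}(w,1,1)$ identifies $H_w$ with $H_1$ and respects $K_\ell$ for $\ell\notin S$, $\ell\nmid w$. The image of $\mathrm{SU}_3(\Q_\ell)$ has bounded index, so there are $O(1)^{\omega(w)+1}$ orbits. Each therefore has volume $\gg w^2$.

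Over $\mathbb C$ we have $\mathfrak{so}_8=\mathfrak{sl}_3\oplus\mathrm{Sym}^3\oplus(\mathrm{Sym}^3)^*$, so $\mathfrak{sl}_3$ has trivial centraliser. An intermediate algebra acts irreducibly on $\mathbb C^8$. It is thus semisimple, hence self-dual as an $\mathfrak{sl}_3$-module, and so equals $\mathfrak{sl}_3$ or $\mathfrak{so}_8$. Translate by $g_w$ and apply Lemma~\ref{l:emv} with $H=H_1(\R)$ and $M=w$. For large $w$ we must have $H'=G(\R)$, which proves this case. The exponents are absolute, since the real groups do not depend on $m$.

For general level we follow~\cite[\S1.6.1]{EMV}. Let $F_t$ be the average of $F-\int_{[G]}F$ along a segment of length $t$ of a one-parameter unipotent subgroup of $H_w(\R)$. The square of the error is at most $\int_{[H_w]}|F_t|^2$. Majorise $|F_t|^2$ by its sum over the fibres of the congruence cover, which has degree $Q^{O(1)}$. This sum is a constant plus a compactly supported function of level $1$, so we obtain the bound
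\[
\ll Q^{O(1)}\big(\|F_t\|_2^2+t^{O(1)}w^{-\delta}\big).
\]
Since $G(\R)$ has property (T), its matrix coefficients decay at a uniform polynomial rate, and $\|F_t\|_2^2\ll Q^{O(1)}t^{-\delta}$. We take $t$ to be a small power of $w$.
\end{proof}

\subsection{The cusp}\label{ss:cusp}
In this subsection $2\leq T_1\leq X^{1/10}$, and $\mathcal W$ is a set of integers $w\in[N,T_1N]$ with $w^\sharp\leq T_1$. We write $\preceq$ for an inequality that holds up to a factor $O_\epsilon(X^\epsilon T_1^{O(1)})$.

\begin{lemma}\label{l:planes}
Let $n_h(R)$ count the totally isotropic sublattices of $\Lambda_h$ of rank $2$ and covolume at most $R$ that have $D\neq0$. For $R\ll T_1^2$ we have
\[
\sum_{w\in\mathcal W}w^3\int_{[H_w]}n_h(R)\,dh\preceq XR^5.
\]
\end{lemma}

\begin{proof}
Unfolding bounds the left side by a sum over the points $\bz$ modulo $\SL_2(\Z)$. By Lemma~\ref{l:mult}, each contributes $\preceq\mathrm{cont}(f_2)^2N^2R^3|D|^{-1/2}$.

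For a contributing point the eigenvalues of $[A,B]$ are $O(R)$. So $D\ll w^4R^6$, and the vector $\xi$ attached to $f_1$ in \S\ref{ss:forms} has length $O(wR)$. A class of forms $f_1$ has
\[
\ll1+(T_1NR)^2|D|^{-1/2}\preceq N^2R^2|D|^{-1/2}
\]
such primitive vectors, and each determines $w$ and $[f_1]$. Let $c$ clear the fixed denominator in Lemma~\ref{l:mult}. By Lemma~\ref{l:dw} the total is
\[
\preceq XR^5\sum_{0<|D|\leq X^{O(1)}}\frac{r^*(c^4m_1D)\,r^*(c^4m_2D)}{|D|},
\]
where $D$ runs over rationals for which both arguments are integral discriminants. This sum is $\lessapprox1$ by Cauchy's inequality and~\eqref{eq:rstar}.
\end{proof}

A non-zero real $e\in V\otimes\R$ with $e^2=0$ has rank one. It has the shape $\pm\mathbf v\mathbf v^*$ with $\mathbf v$ isotropic for the Hermitian form. Since that form has signature $(2,1)$, \emph{two orthogonal vectors of square zero are proportional.}

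\begin{lemma}\label{l:nil}
For $\eta>0$, the set of $h\in[H_w]$ for which $\Lambda_h$ has a primitive vector of square zero and length at most $\eta$ has measure $O(\eta^2w^{-\delta})$.
\end{lemma}

\begin{proof}
Let $\mathcal N(\eta)$ be the average number of such vectors. For $\eta_0$ below a small constant, vectors of length at most $\eta_0$ are mutually orthogonal, so each lattice has at most two of the kind in question. Lemma~\ref{l:equi} and~\eqref{eq:haar} then give $\mathcal N(\eta_0)\ll\eta_0^5+\eta_0^{-O(1)}w^{-\delta}$.

Averaging over $h$ defines an $H_w(\R)$-invariant measure on the two orbits $\{\pm\mathbf v\mathbf v^*\}$. On each it is a multiple of $d\mathbf v/d\langle\mathbf v,\mathbf v\rangle$, which has degree $4$ in $\mathbf v$. Hence $\mathcal N(\eta)=(\eta/\eta_0)^2\mathcal N(\eta_0)$. We take $\eta_0$ to be a small negative power of $w$.
\end{proof}

Call a rational frame, or its image, \emph{admissible} if $f_1$ and $f_2$ are irreducible and define non-isomorphic cubic fields.

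\begin{lemma}\label{l:sing}
Let $\mathcal U\subset V$ be a totally isotropic subspace containing an admissible frame. Every rational singular point $e$ of the cubic form $\det|_{\mathcal U}$ has $e^2=0$, so up to scalars there is at most one. Moreover, $\det|_{\mathcal U}$ is not invariant under translation by a non-zero rational vector.
\end{lemma}

\begin{proof}
A singular point has $e^3=0$ and $\tr(eA)=\tr(e^2A)=0$ for all $A\in\mathcal U$. Suppose that $e^2\neq0$, and choose a basis over $E$ in which $e$ is an upper triangular Jordan block. Then $A_{31}=A_{21}+A_{32}=0$ on $\mathcal U$. So over $E$ our plane has a basis $A,B$ with $A$ upper triangular, and $\det A\neq0$ because $f_2$ is irreducible.

Over $E(\zeta)$ we can scale $A$ to have $A^3=1$ and diagonalise it by an upper triangular matrix. This keeps $B_{31}=0$. In the normal form of Lemma~\ref{l:param} with $w=1$ we then have $UU'=0$, so $\gamma_0^3=-\gamma_2^3$. The two cubics in~\eqref{eq:two} now agree up to sign after a substitution $x\mapsto\pm\zeta^jx$. Thus the two cubic fields become isomorphic over an extension of degree prime to $3$. They are therefore isomorphic, a contradiction.

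If the form is invariant under translation by $e$, then $e$ is singular and so has rank one. Choose a basis over $E$ in which its only non-zero entry is in position $(1,3)$. The equations $\tr(eA)=\tr(eA^2)=0$ become $A_{31}=A_{32}A_{21}=0$. Then $f_2$ has a linear factor over $E$, which is again a contradiction.
\end{proof}

\begin{proposition}\label{p:cusp}
Let $\Theta(h)$ be the number of admissible frames in $\Lambda_h$ of norm at most $T_1$. If $\eta T_1$ is sufficiently small, then
\[
\sum_{w\in\mathcal W}w^3\int_{h\in[H_w],\ \lambda_1\leq\eta}\Theta(h)\,dh\preceq X(\eta+X^{-\delta}).
\]
\end{proposition}

\begin{proof}
Suppose that $\Theta(h)>0$, and pick an admissible frame. Let $e_1,\dots,e_j$ realise those successive minima that are below $c/T_1$, for a small constant $c$. These vectors are isotropic and are orthogonal to each other and to the frame. Together with the frame they span a totally isotropic space $\mathcal U$, of dimension $k\leq4$. Complete them to a basis $e_1,\dots,e_k$ of $\mathcal U$ using vectors of the frame. Put $\mu_i=\lambda_i$ for $i\leq j$ and $\mu_i=T_1$ for $j<i\leq k$, and let $\Delta=\mu_1\cdots\mu_k$. Counting all lattice vectors of norm at most $T_1$ gives
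\[
\Theta(h)\preceq\Delta^{-2}.
\]

We have $\mu_1\geq1/X$ for large $X$. Otherwise all coefficients of $w\det|_{\mathcal U}$ involving $e_1$ would be too small to be non-zero, contrary to Lemma~\ref{l:sing}. So we may fix $k$ and dyadic ranges for the $\mu_i$.

The form $\det|_{\mathcal U}$ is square-free, because $f_2$ is. Hence a generic plane in $\mathcal U$ through a given non-singular vector has $D\neq0$.

\emph{Suppose that $e_1$ is not singular.} Consider the lattices spanned by $e_1$ and $e_k+\sum_{1<i<k}y_ie_i$, with integers $|y_i|\leq10\mu_k/\mu_i$. Here $D$ is a non-zero polynomial of degree at most $6$ in the $y_i$. So $\gg\mu_1\mu_k^{k-1}/\Delta$ of these lattices have $D\neq0$, and all have covolume $O(\mu_1\mu_k)$. By Lemma~\ref{l:planes} and Markov's inequality, such $h$ contribute
\[
\preceq X\frac{(\mu_1\mu_k)^5}{\mu_1\mu_k^{k-1}\Delta}\leq X(\mu_1\mu_k)^{5-k}\preceq X\eta,
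\]
where we used $\Delta\geq\mu_1^{k-1}\mu_k$.

\emph{Suppose that $e_1$ is singular.} Then $k\geq3$, and by Lemma~\ref{l:sing} no vector $e_2+ye_1$ is singular. Use the lattices spanned by $e_2+ye_1$ and $e_k+\sum_{i<k,\,i\neq2}y_ie_i$, with $|y|\leq\mu_2/\mu_1$ and $y_i$ as before. Now $\gg\mu_2^2\mu_k^{k-1}/(\mu_1\Delta)$ of them have $D\neq0$, and their covolume is $O(\mu_2\mu_k)$. Since $\Delta\geq\mu_1\mu_2^{k-2}\mu_k$, the contribution is
\[
\preceq X(\mu_2\mu_k)^{5-k}\preceq X\mu_2.
\]
As $e_1^2=0$, Lemma~\ref{l:nil} shows that it is also $\preceq X^{1-\delta}\mu_1^2\Delta^{-2}\preceq X^{1-\delta}\mu_2^{-6}$. The smaller of the two bounds is $\preceq X^{1-\delta/7}$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:pairs}}
Let $Q=X^{\delta_2}$ and $T=X^{\delta_1}$. Here $\delta_2$ is a small absolute constant and $\delta_1$ is small in terms of $\delta_2$. Let $d\leq T$, and let $\sum^*$ run over fundamental $D$ that are divisible by $d$ and coprime to $m_1m_2$. We have $P\geq0$, and by Proposition~\ref{p:first} the range $|D|\leq X^{1/2}$ is negligible. By dyadic decomposition and smoothing from above and below, it suffices to prove that
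\begin{equation}\label{eq:goal}
\sideset{}{^*}\sum_DW(D/X)P(D)=\beta_\pm^2\sideset{}{^*}\sum_DW(D/X)+O(X^{1+\epsilon}/T)
\end{equation}
for smooth $0\leq W\leq1$ supported on $\pm[1/2,3]$ with $W^{(j)}\ll_jT^j$.

\emph{Step 1: weights.} We define $\phi=\prod_v\phi_v$ on $Z_w$. Let $\phi_\ell$ vanish unless $\bz$ is integral and $D$ satisfies the conditions of $\sum^*$ at $\ell$. In that case let $\phi_\ell=1$ for $\ell\notin S$. For $\ell\in S$ let $1/\phi_\ell$ be the proportion of primitive vectors of $\Z_\ell^2$ at which an integral form in $[f_1]$ is not divisible by $\ell^2$. This proportion is positive because the form is primitive, and it compensates for our restriction $\ell^2\nmid w$.

At the real place put $\phi_\infty=W(D/X)\Psi_1([f_1])\Psi_2(f_2)$. Here
\[
\Psi_1=T^{-6}\psi\big(T^{-3}|m_1D|^{-1/4}\xi\big),
\]
where $\xi$ is the vector attached to $f_1$. The fixed smooth function $\psi\geq0$ is invariant under cube roots of unity and has compact support in the part of the unit ball where $\partial(\xi^3)>0$. Thus $w\asymp T^9N$.

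The orbits $[f_1]$ in a class correspond to the primitive vectors of $I_{f_1}$. Count these in congruence classes to a fixed modulus. For a suitable normalisation of $\psi$, the total weight that $\Psi_1\prod_{\ell\in S}\phi_\ell$ gives to a class is $1+O(1/T)$ if $\rho(f_1)\geq1/T$. It is always $O(1)$.

By a smooth partition of unity, choose $\Psi_2\geq0$ supported on forms with coefficients at most $T^{O(1)}N$. We require its sum over a real $\SL_2(\Z)$-orbit to be at most $1$, to be $1$ if $\rho(f_2)\geq1/T$, and to be $0$ if $\rho(f_2)<1/(2T)$. After dividing the forms by $N$, the derivatives of $\phi_\infty$ of order $j$ are $O_j(T^{O(j+1)})$. The trivial class has $\rho\asymp1/N$ and gets weight zero from both $\Psi_1$ and $\Psi_2$.

Let $\mathcal W$ be the set of $w\asymp T^9N$ with $w^\sharp\leq T^{C_0}$. Let $\Sigma(w)$ be the sum of $\phi$ over the admissible points of $Z_w(\Q)$. By Proposition~\ref{p:first} and Cauchy's inequality, pairs involving an exceptional class are negligible, and
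\begin{equation}\label{eq:step1}
\sideset{}{^*}\sum_DW(D/X)P(D)=\sum_{w\in\mathcal W}\Sigma(w)+O(X^{1+\epsilon}/T).
\end{equation}

\emph{Step 2: lifting.} Let $\chi_\ell$ be the indicator function of $L_\ell^2$. The least norm of a real lift is a locally bounded semialgebraic function on $Z_1(\R)$. It is therefore polynomially bounded in the coordinates and in $1/|D|$. So every point in the support of $\phi_\infty$ has a lift of norm at most $T_1/4$, for some $T_1=T^{O(1)}$. We enlarge $T_1$ so that \S\ref{ss:cusp} applies to $\mathcal W$. Let $\chi_\infty$ be a smooth cutoff that is $1$ on the ball of radius $T_1/2$ and $0$ outside that of radius $T_1$. Put
\[
\Phi_v=\chi_v\cdot\Big(\frac{\phi_v}{\pi_*\chi_v}\circ\pi\Big),
\]
so that $\pi_*\Phi_v=\phi_v$.

On the support of $\Phi_\infty$ we have $\pi_*\chi_\infty\gg1$, and the integral defining it involves only $h$ of norm $T^{O(1)}$. So the derivatives of $\Phi_\infty$ of order $j$ are $O_j(T^{O(j+1)})$. For $\ell\in S$ the function $\Phi_\ell$ is bounded and of bounded level, by compactness. For $\ell\notin S$, Lemma~\ref{l:param} shows that $\Phi_\ell$ is $\chi_\ell/\vol K_\ell$ restricted to $\ell^2\nmid D$, and also to $\ell\mid D$ if $\ell\mid d$.

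M\"obius inversion gives $\Phi=\sum_k\mu(k)\Phi^{(k)}$, where $k$ is square-free and coprime to $S$. In $\Phi^{(k)}$ the conditions $\ell^2\nmid D$ for $\ell\notin S$ are replaced by $k^2\mid D$. This function has level $O(dk^2)$ and size $\preceq w^3$.

\emph{Step 3: passing from $H_w$ to $G$.} Let $\Xi$ be a smooth cutoff on $[G]$ that is $0$ for $\lambda_1\leq Q^{-1}$ and $1$ for $\lambda_1\geq2Q^{-1}$. By Lemma~\ref{l:unfold}, $\Sigma(w)$ is the integral over $[H_w]$ of the part of $\widehat\Phi$ coming from admissible frames. We modify it in five stages. In each, the error summed over $\mathcal W$ is
\begin{equation}\label{eq:err}
\preceq XQ^{-1/7}+X^{1-\delta}Q^{O(1)}.
\end{equation}

(a) Insert the factor $\Xi$. This is allowed by Proposition~\ref{p:cusp}.

(b) Add the inadmissible frames. They occur only if $m=1$ and $f_2$ is $\mathrm{GL}_2(\Z)$-equivalent to a form in $[f_1]$. Then $f_2(x,y)=w$ for some integers $x,y\ll T^{O(1)}$, that is, $\det(xA+yB)=1$. For each $(x,y)$, majorise these frames by $\Phi^{(1)}$ times a smooth cutoff to $|\det(xA+yB)-1|\leq1/Q$. By homogeneity of the determinant, this majorant has integral $\preceq w^3/Q$ over $Y(\A)$. Thanks to the factor $\Xi$, Lemmas~\ref{l:equi} and~\ref{l:unfold} apply and give~\eqref{eq:err}.

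(c) Discard the terms $k>Q$. We bound $\Xi$ by $1$, unfold, and use Lemma~\ref{l:mult}(1) at the primes outside $S$. Each pair of classes has weight $O(1)$ at the other places. Lemma~\ref{l:dw} and~\eqref{eq:rstar} give the bound $\preceq XQ^{-1/7}$.

(d) For each $k\leq Q$, replace $\int_{[H_w]}\Xi\,\widehat{\Phi^{(k)}}$ by $\int_{[G]}\widehat{\Phi^{(k)}}$. We first apply Lemma~\ref{l:equi}, with $Q^{O(1)}$ in place of $Q$, to $w^{-3}\Xi\,\widehat{\Phi^{(k)}}$. We then remove $\Xi$ by~\eqref{eq:haar}, using $\widehat{\Phi^{(k)}}\preceq w^3(\lambda_1\lambda_2\lambda_3\lambda_4)^{-2}$.

(e) Restore the terms $k>Q$. Counting points of $G$ and of the stabiliser of a frame modulo $\ell$ shows that $Y(\Q_\ell)\cap L_\ell^2$ has volume $1+O(\ell^{-2})$. Here the frames that are dependent modulo $\ell$ contribute $O(\ell^{-4})$. For $\ell\nmid w$, the part where $\ell^2\nmid D$ also has volume $1+O(\ell^{-2})$, by Lemma~\ref{l:param} and the comparison of gauge forms in Lemma~\ref{l:unfold}. For $\ell\mid w$, the part where $\ell\mid D$ has volume $O(1/\ell)$, since $D$ is non-zero on the irreducible variety $Y$ modulo $\ell$. Hence $\int_{Y(\A)}\Phi^{(k)}\preceq w^3\gcd(k,w)k^{-2+\epsilon}$, and the sum over $k>Q$ is $\preceq w^3/Q$.

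With $\mathcal J_v(w)=\int_{Z_w(\Q_v)}\phi_v$, Lemma~\ref{l:unfold} and our choice of $\delta_1,\delta_2$ now give
\begin{equation}\label{eq:step3}
\sum_{w\in\mathcal W}\Sigma(w)=\sum_{w\in\mathcal W}\prod_v\mathcal J_v(w)+O(X/T).
\end{equation}

\emph{Step 4: the main term.} Both $\mathcal J_\infty$ and $N\mathcal J_\infty'$ are $O(T^{O(1)}N^3)$, with an exponent independent of $C_0$. For $\ell\in S$ we put $\mathcal J_\ell(w)=0$ when $\ell^2\mid w$. Then $\mathcal J_\ell$ is bounded and has bounded period.

For $\ell\notin S$, the integral forms in $[f_1]$ make up one orbit under translation by $\Z_\ell$, by \S\ref{ss:forms}. So $\mathcal J_\ell(w)$ is $\beta_\ell$ times the measure of those $(c_1,c_2,c_3)\in\Z_\ell^3$ for which $D$ satisfies our conditions. It has period $\ell^2$, and it equals $1+O(\gcd(\ell,w)\ell^{-2})$ for $\ell\nmid d$.

Since $C_0$ is large, we may drop the condition $w^\sharp\leq T^{C_0}$ at a cost $O(X/T)$. For $\ell\notin S$ with $\ell\nmid d$, write $\mathcal J_\ell$ as its mean times $1+E_\ell(w)$, and expand the product. The term indexed by a square-free $k>1$ has period $k^2$, mean zero and size $O(\gcd(k,w)k^{-2+\epsilon})$. We estimate the terms $k>N^{1/4}$ trivially, and sum the others over $w$ in progressions. The right side of~\eqref{eq:step3} becomes
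\[
\int_\R\mathcal J_\infty(w)\,dw\prod_\ell\int_{\Z_\ell}\mathcal J_\ell(w)\,dw+O(X/T).
\]

By our choice of gauge form, the factor at $\ell$ is $\beta_\ell^2$ times the measure of the permitted $D\in\Z_\ell$. For $\ell\in S$ we use here that the weight has mean $1$ on each $\SL_2(\Z_\ell)$-orbit. Folding $\Psi_1$ and $\Psi_2$ modulo $\SL_2(\Z)$ shows that the real factor is $(\beta_\infty^2+O(1/T))\int W(D/X)\,dD$, since the lattices with $\rho<1/T$ have measure $O(T^{-2})$. By~\eqref{eq:mass} and Lemma~\ref{l:first} with $j=0$, the product is the main term of~\eqref{eq:goal} up to $O(X/T)$. Together with~\eqref{eq:step1} this proves~\eqref{eq:goal}.\qed

\section{Arithmetic statistics}\label{s:stat}
By the Selberg--Delange method, for $\kappa>0$ we have
\begin{equation}\label{eq:sd}
\sum_{D\in\D^\pm(X)}\kappa^{\omega(D)}\sim\frac3{\pi^2\Gamma(\kappa)}\prod_p\frac{p+\kappa}{p+1}\Big(1-\frac1p\Big)^{\kappa-1}\cdot X(\log X)^{\kappa-1}.
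\end{equation}
By genus theory, $h_2(D)=2^{\omega(D)-2}$ if $D>0$ has a prime factor congruent to $3$ modulo $4$, and $h_2(D)=2^{\omega(D)-1}$ otherwise.

\subsection{Proof of Theorem~\ref{t:second} and Corollary~\ref{c:div}}
Theorem~\ref{t:pairs} with $m_1=m_2=1$ and Lemma~\ref{l:first} give
\begin{equation}\label{eq:square}
\sum_{D\in\D^\pm(X),\ d\mid D}r(D)^2=\frac{3(\beta_\pm^2+2\beta_\pm)X}{\pi^2\sigma(d)}+O(X^{1-\delta})
\end{equation}
for square-free $d\leq X^\delta$ coprime to $6$. Take $d=1$. The average of $(r+1)^2$ is $\beta_\pm^2+4\beta_\pm+1$, which is $6$ or $22$. So $h_3^2$ has average $6$ over $\D^-(X)$ and $22/9$ over $\D^+(X)$, with a power saving. This is Theorem~\ref{t:second}.

Since $h_3$ is a power of $3$, the indicator function of $h_3=1$ is at most $(h_3-3)(h_3-9)/16$. The averages of this function are $9/16$ and $121/144$, which gives Corollary~\ref{c:div}.\qed

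\subsection{Proof of Theorem~\ref{t:order}}
Put $\kappa=2^s$. The lower bound follows from $h_3\geq1$ and~\eqref{eq:sd}. For the upper bound use $h_3^t\leq(r+1)^2$, and apply Lemma~\ref{l:sieve} with $\chi_X=(r+1)^2$ and $\mathcal P$ empty. Its hypothesis holds by~\eqref{eq:square} and Lemma~\ref{l:first}.\qed

\subsection{Proof of Theorem~\ref{t:mult}}
Put $r_0=r-\beta_\pm$, which is a constant multiple of $h_3-c^\pm$, and put $\mathcal X=X(\log X)^{\kappa-1}$. Fix a large $J$. Let $\mathcal P$ be the set of primes $p\leq2^J$ with $p\equiv1\pmod8$, and let $\nu,\Pi$ be as in Lemma~\ref{l:sieve}. Put $\mathcal L=\sum_{p\in\mathcal P}\kappa/(p+\kappa)$. Below, $X$ is large in terms of $J$, and the implied constants in bounds involving $\mathcal X$ depend only on $\kappa$.

By Lemma~\ref{l:first}, the weight $(r+1)\kappa^\nu(\nu-\mathcal L)^2$ satisfies the hypothesis of Lemma~\ref{l:sieve} with
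\[
\gamma=\frac{3(\beta_\pm+1)}{\pi^2}\,\Pi\sum_{p\in\mathcal P}\frac{\kappa p}{(p+\kappa)^2}\ll\Pi\mathcal L.
\]
Hence $\sum_D(r+1)\kappa^\omega(\nu-\mathcal L)^2\ll\mathcal L\mathcal X$. Cauchy's inequality and Theorem~\ref{t:order} give
\begin{equation}\label{eq:tk}
\mathcal L\sum_{D\in\D^\pm(X)}F(|D|)r_0(D)=\sum_{D\in\D^\pm(X)}F(|D|)r_0(D)\nu(D)+O(\mathcal L^{1/2}\mathcal X).
\end{equation}

Let $\mathcal P_j=\mathcal P\cap(2^j,2^{j+1}]$, with corresponding $\nu_j$ and $\Pi_j$. Apart from the finitely many terms $D\in\mathcal P$, the sum on the right of~\eqref{eq:tk} equals
\[
\sum_j\sum_{D\in\D^\pm(2^{-j}X)}F(|D|)B_j(D),\qquad
B_j(D)=\sum_{\substack{p\in\mathcal P_j,\ p\nmid D\\ p\leq X/|D|}}F(p)r_0(pD).
\]

We apply Lemma~\ref{l:sieve} to $\mathcal P_j$ and the weight $\kappa^{\nu_j}|B_j|^2$. To check its hypothesis, open the square and write $\kappa^{\nu_j(D)}=\sum_e(\kappa-1)^{\omega(e)}$, where $e$ runs over the square-free divisors of $D$ composed of primes in $\mathcal P_j$. The terms with two distinct primes are $O_J(X^{1-\delta})$, by Theorem~\ref{t:pairs} and Lemma~\ref{l:first}. It is essential here that $\delta$ does not depend on the two primes. By~\eqref{eq:square} the function $r_0^2$ has average $2\beta_\pm$, so the diagonal terms give
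\[
\gamma=\frac{6\beta_\pm}{\pi^2}\,\Pi_j\sum_{p\in\mathcal P_j}\frac{|F(p)|^2}{p+\kappa}\ll\Pi_j.
\]
If $\gamma=0$ then $B_j=0$. In either case $\sum_D\kappa^{\omega(D)}|B_j(D)|^2\ll\mathcal X$.

By Cauchy's inequality and~\eqref{eq:sd}, the $j$-th block contributes $O(2^{-j/2}\mathcal X)$. Summing over $j$ and returning to~\eqref{eq:tk}, we obtain
\[
\limsup_{X\to\infty}\frac1{\mathcal X}\Big|\sum_{D\in\D^\pm(X)}F(|D|)r_0(D)\Big|\ll\mathcal L^{-1/2}.
\]
The theorem follows, since $\mathcal L\to\infty$ as $J\to\infty$.\qed

\subsection{Proof of Theorem~\ref{t:asym}}
Let $\kappa=2^s$. For $D<0$ we have $h_2(D)^s=\kappa^{\omega(D)-1}$, and the result follows from Theorem~\ref{t:mult} and~\eqref{eq:sd}. For $D>0$ we have
\[
h_2(D)^s=\kappa^{\omega(D)-2}+(\kappa^{-1}-\kappa^{-2})F(D),
\]
where $F$ is the restriction of $\kappa^\omega$ to integers with no prime factor congruent to $3$ modulo $4$. Theorem~\ref{t:mult} applies to both terms. The sum of $F$ up to $X$ is $O(X(\log X)^{\kappa/2-1})$, so the main term is $\frac43\kappa^{-2}$ times~\eqref{eq:sd}.\qed

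\end{document}
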